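# Very singular points on curves, and uniform approximation to the powers of a real number

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct transcendental real numbers whose uniform exponent of polynomial approximation in degree $n$ exceeds Dirichlet's value $n$. They form a set of positive Hausdorff dimension. Their existence was open for every $n\ge3$. More generally, we prove that every analytic nondegenerate curve in $\mathbb R^n$ contains totally irrational very singular points.

## 1. Introduction

For $\mathbf y\in\mathbb R^n$, let $\widehat w(\mathbf y)$ be the supremum of the $w$ such that, for **every** large $t$, some nonzero $P=(p_0,\dots,p_n)\in\mathbb Z^{n+1}$ satisfies
$$\|P\|\le t,\qquad |p_0+p_1y_1+\dots+p_ny_n|\le t^{-w}.$$
Dirichlet's theorem gives $\widehat w(\mathbf y)\ge n$. The point $\mathbf y$ is *very singular* if $\widehat w(\mathbf y)>n$. It is *totally irrational* if $1,y_1,\dots,y_n$ are linearly independent over $\mathbb Q$. For transcendental $\xi$, put $\widehat w_n(\xi)=\widehat w(\xi,\dots,\xi^n)$, and let $\widehat\lambda_n(\xi)\ge1/n$ be the corresponding uniform exponent of simultaneous rational approximation.

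An analytic curve $\mathbf f=(f_1,\dots,f_n)$ is *nondegenerate* if $1,f_1,\dots,f_n$ are linearly independent over $\mathbb R$. Beresnevich [2] proved that every such curve contains badly approximable points. He deduced that there are transcendental numbers for which Dirichlet's theorem in degree $n$ can be improved by at most a constant factor. Under Dani's correspondence these points give bounded trajectories. We solve the existence problem at the opposite extreme, where the trajectory diverges at a linear rate.

### Previous results

It was once conjectured that $\widehat w_n(\xi)=n$ for all transcendental $\xi$. Roy [14] disproved this for $n=2$, and Bugeaud and Laurent [3] gave further examples in that degree. For $n\ge3$ the question has remained open; see [12, §1] and [13]. Work has concentrated on upper bounds. Davenport and Schmidt [4] proved $\widehat w_n\le2n-1$. Poëls [12] proved $\widehat w_3\le2+\sqrt5$, and $\widehat w_n\le 2n-\frac13n^{1/3}$ for large $n$.

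Kleinbock, Moshchevitin and Weiss [10] found totally irrational very singular points on every connected analytic manifold of dimension **at least two** that lies in no rational hyperplane. Their method does not apply to curves. Such points are known on conics defined over $\mathbb Q$ (Roy [15]). Very recently Moshchevitin [11] found them on the planar curve $(x,x^3)$, with $\widehat w\ge(4+\sqrt7)/3$.

### New results

**Theorem 1.** *Let $n\ge2$. In every interval, the set of transcendental $\xi$ with*
$$\widehat w_n(\xi)\ge n+(24n)^{-3}$$
*has positive Hausdorff dimension.*

By German's inequality $\widehat\lambda_n\ge(\widehat w_n-1)/((n-1)\widehat w_n)$ [7], these numbers also satisfy $\widehat\lambda_n(\xi)>1/n$.

**Theorem 2.** *Let $n\ge2$, and let $\mathbf f:I\to\mathbb R^n$ be an analytic nondegenerate curve.*

*(a) For continuum many $\xi\in I$, the point $\mathbf f(\xi)$ is totally irrational and $\widehat w(\mathbf f(\xi))\ge n+(24n)^{-3}$.*

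*(b) The set of $\xi$ for which $\mathbf f(\xi)$ is totally irrational and very singular has packing dimension at least $1/(n+1)$.*

*(c) If $\mathbf f(I)$ lies on an algebraic curve defined over $\overline{\mathbb Q}$, the set in (a) has positive Hausdorff dimension.*

In even degree there are explicit examples with a much larger exponent. For an integer $s\ge3$, define words on the letters $1,2$ by $m_0=2$, $m_1=1$ and $m_{k+1}=m_k^sm_{k-1}$. Let $\xi_s=[0;u_1,u_2,\dots]$, where $u=\lim m_k$. Put $\rho=(s+\sqrt{s^2+4})/2$.

**Theorem 3.** *The number $\xi_s$ is transcendental, and $\widehat w_n(\xi_s)\ge n+n/(2\rho)$ for every even $n$ with $2\le n\le2s-4$. In particular, for even $n$ and $s=n/2+2$,*
$$\widehat w_n(\xi_s)>n+1-\frac5{n+5}.$$

### The idea

As in Khintchine's construction of singular vectors, we build a chain of integer linear forms, each very small near a zero of the next.

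Suppose that a form $P$ of height $h$ vanishes at the point of the curve with parameter $\alpha$. Minkowski's theorem suggests a form $Q$ of large height $Y$ with a zero at distance about $Y^{-n}/h$ from $\alpha$. At that zero, $|P|\approx|P'(\alpha)|Y^{-n}/h$. This is just Dirichlet's bound if $|P'(\alpha)|\approx h$. It is better if the hyperplane $P=0$ is *nearly tangent* to the curve. Forms with small derivative are a case to be discarded in [2, §4]. Here they drive the construction.

The form $Q$ need not be nearly tangent, so the gain does not repeat automatically. We restore it by moving $Q$ in $Q+\mathbb ZP$ until its zero almost coincides with the zero of a new nearly tangent form. If this fails, then $\alpha$ has an unusually good approximation, which supplies a nearly tangent form directly. The only remaining obstruction is that the point lies on two rational hyperplanes. We deal with that first.

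## 2. Common zeros of two forms

Shrink $I$ and change the parameter, so that $I$ is compact, $\mathbf f$ is analytic near $I$, and $f_1(x)=x$. Write $f=(1,x,f_2,\dots,f_n)$ and $P(x)=P\cdot f(x)$ for $P\in\mathbb R^{n+1}$. Norms are Euclidean. On $I$ we have $|P(x)|,|P'(x)|,|P''(x)|\ll\|P\|$.

Given $P_*\in\mathbb Z^{n+1}$ and an integer $M\ge1$, put
$$\mathcal G=\{P\in\mathbb Z^{n+1}\setminus\{0\}: gP\equiv P_*\ (\mathrm{mod}\ M)\text{ for some integer }g\ne0\}.$$
If $P\in\mathcal G$ and $0\neq T\equiv P\pmod M$, then $T$ and the primitive vector obtained from $T$ both lie in $\mathcal G$.

Let $E(t)$ be the set of $x\in I$ such that $P(x)=R(x)=0$ for some linearly independent $P\in\mathcal G$ and $R\in\mathbb Z^{n+1}$ of norm at most $t$.

**Proposition 4.** *One can choose $P_*$ and $M$ so that $\#E(t)\ll_\eta t^\eta$ for every $\eta>0$. Under the hypothesis of Theorem 2(c), one can also arrange that, for some constant $A$,*
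$$|R(\alpha)|\gg(\|P\|\,\|R\|)^{-A}\tag{1}$$
*whenever $P\in\mathcal G$, $P(\alpha)=0$, and $R\in\mathbb Z^{n+1}$ is independent of $P$.*

For the curve $(x,\dots,x^n)$ this is immediate. Take $M=2$, and let $P_*$ be a polynomial whose reduction modulo $2$ is irreducible of degree $n$. Every $P\in\mathcal G$ is then irreducible over $\mathbb Q$ of degree $n$. So $E(t)$ is empty, and (1) is Liouville's inequality. A reader interested only in Theorem 1 may go to §3.

For general curves we use three published results.

* **Hilbert's irreducibility theorem in progressions** [16, §4.4]. Let $K$ be a number field, and let $\Phi\in K[\mathbf t,\mathbf x]$ be irreducible in $K(\mathbf t)[\mathbf x]$. Then $\Phi(\mathbf t,\cdot)$ is irreducible over $K$ for all integer vectors $\mathbf t$ in some congruence class.

* **Bertini's theorem** [9, Proposition 18.10]. Let $V\subset\mathbb P^n(\mathbb C)$ be irreducible, of dimension at least $2$, and contained in no hyperplane. Then a general hyperplane section of $V$ is irreducible and spans the hyperplane.

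* **The Habegger–Pila form of the Pila–Wilkie theorem** [8, Corollary 7.2]. Let $\mathcal Z\subset\mathbb R^m\times\mathbb R$ be definable in an o-minimal structure, and let $\eta>0$. There is $c$ with the following property. Suppose that $t\geq1$ and that more than $ct^\eta$ values of $x$ occur in points $(\mathbf z,x)\in\mathcal Z$ with $\mathbf z$ rational of height at most $t$. Then $\mathcal Z$ contains a continuous path $(\mathbf z(u),x(u))$ with $\mathbf z$ semialgebraic and $x$ nonconstant.

*Proof of Proposition 4.* Let $V\subset\mathbb P^n(\mathbb C)$ be the Zariski closure of $f(I)$. By analyticity, $V$ is irreducible and every subarc is Zariski dense in it. By nondegeneracy, $V$ lies in no hyperplane.

**Suppose $\dim V=1$.** Let $d$ be its degree and $\Phi(P,R)$ its Chow form. Thus $\Phi$ is absolutely irreducible, is homogeneous of degree $d$ in each argument, and vanishes exactly when $P$ and $R$ have a common zero on $V$. For $P\ne0$, the form $\Phi(P,\cdot)$ is a product of $d$ linear forms $R\mapsto R\cdot y$, where $y$ runs over $V\cap\{P=0\}$ with multiplicities.

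Let $\mathcal A$ be the $\mathbb Q$-algebra generated by the coefficients of $\Phi$, and let $F$ be its fraction field. Absolute irreducibility persists on a nonempty open subset of $\operatorname{Spec}\mathcal A$, by the Bertini–Noether theorem [6, Proposition 9.4.3]. Choose a regular closed point $\mathfrak m$ in that subset. Its residue field $K$ is a number field.

Hilbert's theorem gives a class $P_*+M\mathbb Z^{n+1}$ on which the reduction of $\Phi(P,\cdot)$ is irreducible over $K$. The local ring $\mathcal A_{\mathfrak m}$ is factorial, so Gauss's lemma shows that $\Phi(P,\cdot)$ is irreducible over $F$. By homogeneity this holds for every $P\in\mathcal G$.

For such $P$, the section $V\cap\{P=0\}$ therefore consists of $d$ distinct points, conjugate over $F$. An integer form $R$ vanishing at one of them vanishes at all of them. If $R$ were independent of $P$, a nonzero combination of $P$ and $R$ would vanish at $d+1$ points of $V$. By Bézout's theorem it would vanish on $V$, which is impossible. So $E(t)$ is empty, and $\Phi(P,R)\ne0$ for integer $R$ independent of $P$.

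If $V$ is defined over $\overline{\mathbb Q}$, we may take the coefficients of $\Phi$ to be algebraic integers. Taking the norm gives $|\Phi(P,R)|\gg(\|P\|\|R\|)^{-A'}$ for some $A'$. On the other hand, if $P(\alpha)=0$, then $\Phi(P,\cdot)$ vanishes at $R-(R(\alpha),0,\dots,0)$. Hence $|\Phi(P,R)|\ll|R(\alpha)|(\|P\|\|R\|)^d$. This proves (1).

**Suppose $\dim V\ge2$.** Choose a nonzero homogeneous polynomial $G$ such that the conclusion of Bertini's theorem holds for $\{P=0\}$ whenever $G(P)\ne0$. Write $G=\sum c_iG_i$, where the $G_i$ are nonzero integer polynomials and the $c_i\in\mathbb C$ are linearly independent over $\mathbb Q$. Choose $P_*$ and a prime $M$ with $M\nmid G_1(P_*)$. Then $G(P)\ne0$ for all $P\in\mathcal G$.

The set
$$\mathcal Z=\{(P,R,x)\in\mathbb R^{2n+2}\times I:\ G(P)\ne0,\ P\wedge R\ne0,\ P(x)=R(x)=0\}$$
is definable in the o-minimal structure $\mathbb R_{\rm an}$. If the bound for $\#E(t)$ fails, then $\mathcal Z$ contains a path along which $(P,R)$ is semialgebraic and $x$ is nonconstant.

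Let $\Gamma$ be the complex Zariski closure of the $(P,R)$-part of this path, intersected with the open set $\{G(P)\ne0,\ P\wedge R\ne0\}$. Then $\dim\Gamma\le1$. Put
$$W=\{(P,R,y)\in\Gamma\times V:\ P\cdot y=R\cdot y=0\}.$$
For $(P,R)\in\Gamma$, the section $V\cap\{P=0\}$ is irreducible and $R$ does not vanish identically on it. So every fibre of $W\to\Gamma$ has dimension at most $\dim V-2$, and $\dim W<\dim V$. But the image of $W$ in $V$ contains a subarc, which is Zariski dense. This is a contradiction. ∎

## 3. The main step

Fix $P_*$ and $M$ as in Proposition 4, and fix
$$0<\gamma\le\frac1{24n},\qquad\delta=\gamma^3,\qquad\omega=n+\delta.$$
From now on, implied constants depend only on the curve, $P_*$, $M$ and $\gamma$. We measure tangency by
$$\sigma(P,x)=\|P\|/|P'(x)|.$$

A **node** is a triple $(P,\alpha,H)$, where $H$ exceeds a sufficiently large constant, such that:

* **(N1)** $P\in\mathcal G$ is primitive, $\|P\|\le H$, $P(\alpha)=0$, and the interval $J=[\alpha-H^{-2n},\alpha+H^{-2n}]$ lies in $I$.
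* **(N2)** $H^{\gamma/5}\le\sigma(P,\alpha)\le H^{3\gamma}$.
* **(N3)** $\alpha\notin E(H^{6/\gamma})$.

Fix a node, and put $h=\|P\|$, $\sigma=\sigma(P,\alpha)$ and $Y=H^{2/\gamma}$. Then $|P'(\alpha)|=h/\sigma$, and
$$h\le Y^{\gamma/2},\qquad\sigma^n\le Y^{\gamma/16},\qquad\sigma^{1/n}\ge Y^{2\delta}.\tag{2}$$

Let $\langle S\rangle$ be the norm of the orthogonal projection of $S$ to $P^\perp$. Since $P$ is primitive, $\mathbb Z^{n+1}$ projects to a lattice $\Lambda\subset P^\perp$ of covolume $1/h$. Each $v\in\Lambda$ lifts to an integer vector of norm at most $\|v\|+h$. Since $f(\alpha)\in P^\perp$, the value $S(\alpha)$ depends only on the projection of $S$. For $0<\varrho\le1\le Z$, the symmetric convex body
$$B(Z,\varrho)=\{v\in P^\perp:\ \|v\|\le Z,\ h|v(\alpha)|\le\varrho\}$$
has volume $\asymp Z^{n-1}\varrho/h$.

We record one estimate for repeated use. Suppose that $Z\ge Y^{2/5}$ and $\|S\|\ll Z$, and that $T=S+lP$ satisfies $|T'(\alpha)|\ll Z$. Then $|l|h/\sigma\ll Z$. By (2), $\sigma^n\le Z^{\gamma/6}$, and so
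$$\|T\|\ll\sigma Z,\qquad\|T\|^\omega\ll Z^{n+\gamma/4}.\tag{3}$$

**Proposition 5.** *There are $Z\ge Y^{2/5}$, a vector $S\in M\mathbb Z^{n+1}$, and a set $\mathcal L$ of at least $Z^{1-12\gamma}$ integers $l\equiv1\pmod M$ with the following properties. First,*
$$\|S\|\ll Z,\qquad Z^{1-n-\gamma}\ll h|S(\alpha)|\ll Z^{1-n}.\tag{4}$$
*Second, for each $l\in\mathcal L$ the form $T=S+lP$ satisfies*
$$Z^{1-11\gamma/2}\ll|T'(\alpha)|\ll Z^{-\gamma/2}\langle S\rangle.\tag{5}$$
*Third, for each such $T$ there is a nonzero $Q\in\mathbb Z^{n+1}$ with $\|Q\|\ll Z$ such that, with $\nu=-T(\alpha)/T'(\alpha)$,*
$$|\nu P'(\alpha)|\le\tfrac12\|Q\|^{-\omega},\qquad|Q(\alpha)+\nu Q'(\alpha)|\le\tfrac12\|T\|^{-\omega}.\tag{6}$$
*If (1) holds, then $Z\le H^{A_1}$ for a constant $A_1$.*

*Proof.* We distinguish two cases, according to whether the following holds:
$$h|U(\alpha)|>\max(Y,\langle U\rangle)^{1-n-\gamma}\quad\text{for all }U\in\mathbb Z^{n+1}\setminus\mathbb ZP\text{ with }\langle U\rangle\le Y^2.\tag{7}$$

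### Case 1: (7) fails

Let $U$ violate (7). We may assume that $\|U\|\le Y^2+h\le Y^3$, so $U(\alpha)\ne0$ by (N3). Let $m$ be the least positive multiple of $M$ with
$$m^{n+\gamma}\,h|U(\alpha)|\,\langle U\rangle^{n-1+\gamma}\ge1.$$
The coefficient of $m^{n+\gamma}$ is at most $1$, so the left side is $\asymp1$.

Put $Z=m\langle U\rangle$. Since $\langle U\rangle=\|P\wedge U\|/h\ge1/h$, we have
$$Z^{n+\gamma}\ge\frac{\langle U\rangle}{h|U(\alpha)|}\ge\frac{Y^{n-1+\gamma}}h\ge Y^{n-1}.$$
Hence $Z\ge Y^{2/5}$. The first inequality is sharp up to a constant, so (1) implies $Z\le H^{A_1}$.

Subtract a multiple of $MP$ from $mU$ to obtain $S\in M\mathbb Z^{n+1}$ with $\|S\|\le Z+Mh\ll Z$. Then $\langle S\rangle=Z$ and $h|S(\alpha)|\asymp Z^{1-n-\gamma}$. This gives (4).

Let $\mathcal L$ consist of the $l\equiv1\pmod M$ for which
$$Z^{1-\gamma/2}\le(S+lP)'(\alpha)\le2Z^{1-\gamma/2}.$$
Their number is $\gg Z^{1-\gamma/2}/h\ge Z^{1-2\gamma}$, and (5) holds for them. Moreover $|\nu P'(\alpha)|\ll Z^{-n-\gamma/2}$, which is at most $\frac12\|T\|^{-\omega}$ by (3). Since $\|P\|\le Z\le\|T\|$, both inequalities in (6) hold with $Q=P$.

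### Case 2: (7) holds

**Step A: the gain from tangency.** We claim that there are $R\in\mathbb Z^{n+1}\setminus\mathbb ZP$ and $X\in\{Y,\sigma^{1/n}Y\}$ such that $R'(\alpha)$ has the sign of $P'(\alpha)$ and, with $D=|R'(\alpha)|$,
$$\|R\|\ll X,\qquad D\ge\frac Y\sigma,\qquad h|R(\alpha)|\ll Y^{1-n},\qquad\frac{|R(\alpha)P'(\alpha)|}D\ll\sigma^{-1/n}X^{-n}.\tag{8}$$

Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of $B(Y,\sigma^{-1/n}Y^{1-n})$ with respect to $\Lambda$. Minkowski's second theorem gives $\lambda_1\cdots\lambda_n\asymp\sigma^{1/n}$. Choose integer vectors $R_1,\dots,R_n$, independent modulo $P$, with
$$\|R_i\|\le\lambda_iY+h,\qquad h|R_i(\alpha)|\le\lambda_i\sigma^{-1/n}Y^{1-n},\qquad R_i'(\alpha)P'(\alpha)\ge0.$$

If $\lambda_1\le1$, take $X=Y$ and $R=R_1+\lceil Y/h\rceil P$. Then $D\ge Y/\sigma$, and (8) follows.

If $\lambda_1>1$, then every $\lambda_i\ll\sigma^{1/n}$. Take $X=\sigma^{1/n}Y$, and put $\tau=\max_i|R_i'(\alpha)|/(\lambda_iY)$. The linear map
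$$v\mapsto(v(\alpha),v'(\alpha),v_2,\dots,v_n)$$
has determinant $1$. Expand the nonzero integer $\det(P,R_1,\dots,R_n)$ in these coordinates. The first coordinate of $P$ is $0$, its second has size $h/\sigma$, and the others have size at most $h$. Therefore
$$1\ll\lambda_1\cdots\lambda_n\,\frac{\sigma^{-1/n}Y^{1-n}}h\Big(\frac h\sigma Y^{n-1}+h\tau Y^{n-1}\Big)\ll\frac1\sigma+\tau.$$
Since $\sigma$ is large, $\tau\gg1$. Let $R=R_i$ attain the maximum defining $\tau$. Then $D\gg\lambda_iY$, and
$$\frac{|R(\alpha)P'(\alpha)|}D\ll\sigma^{-1/n}\sigma^{-1}Y^{-n}=\sigma^{-1/n}X^{-n}.$$
The other assertions in (8) follow from $1<\lambda_i\ll\sigma^{1/n}$. This proves the claim.

For real $k\in[0,Y/h]$, put $Q_k=R+kP$. Then
$$\|Q_k\|\ll X,\qquad D\le|Q_k'(\alpha)|\le2D.\tag{9}$$

**Step B: the choice of $S$.** Put $Z=Y^{1+2\gamma/(n-1)}$. Then
$$X\le Z\le Y^{1+2\gamma},\qquad Z^{n-1}=Y^{n-1+2\gamma},\qquad Z^n\le Y^{n+4\gamma}.$$
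In particular, $Z$ is at most a fixed power of $H$.

Apply Minkowski's first theorem to $B(Z,CZ^{1-n})$, with $C$ a large constant. Lift the resulting point and multiply it by $M$. This gives $S\in M\mathbb Z^{n+1}\setminus\mathbb ZP$ with $\|S\|\ll Z$ and $h|S(\alpha)|\ll Z^{1-n}$.

Condition (7) gives the lower bound in (4). It also gives $\langle S\rangle>Y$, because $Z^{1-n}=Y^{1-n-2\gamma}$. Applied to $R$, it gives
$$h|R(\alpha)|\gg X^{1-n-\gamma}\ge\sigma^{-1}Y^{1-n-\gamma}.$$
Hence the ratio $b=S(\alpha)/R(\alpha)$ satisfies
$$Z^{-3\gamma}\ll|b|\ll\sigma Y^{-\gamma}.\tag{10}$$
By (2), it follows that
$$|b|X\ll Y^{1-15\gamma/16}\le Z^{-\gamma/2}\langle S\rangle.\tag{11}$$

**Step C: making two zeros almost coincide.** For $j\in\mathbb Z$, put $T_j=S+(1+Mj)P$. Define the real number $k(j)$ by
$$T_j'(\alpha)=b\,\big(R'(\alpha)+k(j)P'(\alpha)\big).\tag{12}$$
Then $k(j)=k(0)+j\vartheta$, where $\vartheta=M/b$. We want $k(j)$ to be close to an integer.

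By Dirichlet's theorem, there are coprime integers $p,q$ with $1\le q\le Y^{1/2}$ and $|q\vartheta-p|\le Y^{-1/2}$. We show that $q$ is large. The vector $U=qMR-pS$ satisfies
$$U(\alpha)=S(\alpha)(q\vartheta-p),\qquad\|U\|\ll qZ/|b|\ll qY^{1+11\gamma/2}.$$
In particular, $\|U\|\le Y^2$.

If $U\in\mathbb ZP$, then the projection of $S$ is $b$ times that of $R$. This gives $\langle S\rangle\ll|b|X$, contrary to (11). So (7) applies to $U$, and yields
$$\max(Y,\langle U\rangle)^{n-1+\gamma}\gg Z^{n-1}Y^{1/2}=Y^{n-1/2+2\gamma}.$$
Since
$$\frac{n-1/2+2\gamma}{n-1+\gamma}>1+\frac1{2n}\ge1+12\gamma,$$
we get $\|U\|\ge Y^{1+12\gamma}$. Hence $q\ge Y^{6\gamma}$.

As $j$ runs over any $q$ consecutive integers, the numbers $k(j)$ modulo $1$ lie within $Y^{-1/2}$ of the respective points of a translate of $\frac1q\mathbb Z/\mathbb Z$. So at least $qY^{-6\gamma}$ of these $j$ satisfy
$$\operatorname{dist}(k(j),\mathbb Z)\le2Y^{-6\gamma}.\tag{13}$$

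The $j$ with $1\le k(j)\le Y/h-1$ form a block of $\gg|b|Y/h\gg Y^{1-4\gamma}$ consecutive integers. This block is much longer than $q$. Thus $\gg Y^{1-10\gamma}$ of its elements satisfy (13). Let $\mathcal L$ be the set of the corresponding $l=1+Mj$. Since $Z\le Y^{1+2\gamma}$, we have $\#\mathcal L\ge Z^{1-12\gamma}$.

**Step D: verification.** Take such a $j$, and put $T=T_j$. Let $k$ be the integer nearest to $k(j)$, and put $Q=Q_k$. Then $Q\ne0$ and $\|Q\|\ll X\le Z$.

By (9) and (12), $|T'(\alpha)|\asymp|b|D$. Since $D\ll X$, the upper bound in (5) follows from (11). The lower bound follows from
$$|b|D\gg Z^{-3\gamma}Y/\sigma\ge Z^{1-5\gamma}/\sigma.$$

Since $T(\alpha)=bR(\alpha)$, equation (12) gives $\nu=-R(\alpha)/Q_{k(j)}'(\alpha)$. By (8), (9) and (2),
$$|\nu P'(\alpha)|\,\|Q\|^\omega\ll\sigma^{-1/n}X^\delta\le Y^{-\delta/2}.$$
This proves the first inequality in (6). For the second, (8) and (13) give
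$$|Q(\alpha)+\nu Q'(\alpha)|=|k-k(j)|\,|\nu P'(\alpha)|\ll Y^{-n-6\gamma},$$
while (3) gives $\|T\|^\omega\ll Z^{n+\gamma/4}\le Y^{n+5\gamma}$. ∎

## 4. A tree of nodes

We pass from the linear estimates (6) to actual zeros by one step of Newton's method.

**Lemma 6.** *Let $T'(\alpha)\ne0$, and put $\nu=-T(\alpha)/T'(\alpha)$. Suppose that $|\nu|\sigma(T,\alpha)$ is sufficiently small and that $[\alpha-2|\nu|,\alpha+2|\nu|]\subset I$. Then $T$ has a zero $\beta$ with*
$$|\beta-\alpha|\asymp|\nu|,\qquad\beta=\alpha+\nu+O(\nu^2\sigma(T,\alpha)),\qquad\sigma(T,\beta)\asymp\sigma(T,\alpha).$$

*Proof.* On that interval, $T'(x)=T'(\alpha)\big(1+O(|\nu|\sigma(T,\alpha))\big)$. Apply the intermediate value and mean value theorems. ∎

**Proposition 7.** *Let $(P,\alpha,H)$ be a node, and let $Z$ be given by Proposition 5. There are at least $Z^{1-13\gamma}$ nodes $(P_+,\beta,Z^2)$, called its children, with the following properties.*

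*(i) Their intervals $J_+$ lie in $J$ and are at mutual distance at least $Z^{-n-1-2\gamma}$.*

*(ii) For each child there is a nonzero $Q\in\mathbb Z^{n+1}$ such that*
$$|P(x)|\le\|Q\|^{-\omega},\qquad|Q(x)|\le\|P_+\|^{-\omega}\qquad\text{for all }x\in J_+.\tag{14}$$

*Proof.* Let $T=S+lP$ with $l\in\mathcal L$. We have $\|T\|\ge\langle S\rangle$ and $\sigma\le Z^{\gamma/12}$. So (3), (4) and (5) give
$$Z^{\gamma/2}\ll\sigma(T,\alpha)\ll Z^{23\gamma/4},\qquad Z^{-n-\gamma}/h\ll|\nu|\ll Z^{-n+6\gamma}.\tag{15}$$
In particular, $|\nu|\le Z^{-1}\le H^{-19n}$. Lemma 6 applies and gives a zero
$$\beta=\alpha+\nu+O(Z^{-2n+18\gamma}).$$

Let $P_+$ be the primitive vector obtained from $T$. It lies in $\mathcal G$, because $T\equiv P\pmod M$, and it has norm at most $Z^2$. The interval $J_+$, of radius $Z^{-4n}$ about $\beta$, lies in $J$. So (N1) holds for $(P_+,\beta,Z^2)$. Condition (N2) follows from (15), because $\sigma(P_+,\beta)=\sigma(T,\beta)\asymp\sigma(T,\alpha)$.

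For $x\in J_+$ and $F\in\{P,Q\}$, Taylor's formula gives
$$F(x)=F(\alpha)+\nu F'(\alpha)+O(Z^{1-2n+18\gamma}).$$
Since $n\ge2$ and $\gamma\le1/48$, the error is $O(Z^{-n-1/2})$. Both $\|Q\|^\omega$ and $\|T\|^\omega$ are $\ll Z^{n+\gamma/4}$. Hence (6) implies (14).

Now let $\tilde l\ne l$ be another element of $\mathcal L$, with corresponding $\tilde\nu$ and $\tilde\beta$. Then $T(\tilde\beta)=(l-\tilde l)P(\tilde\beta)$. Since $|\tilde\nu|\sigma$ is small,
$$|P(\tilde\beta)|\asymp|\tilde\nu|h/\sigma\gg Z^{-n-\gamma}/\sigma.$$
On the other hand, $|T(\tilde\beta)|\ll\sigma Z|\beta-\tilde\beta|$. Thus $|\beta-\tilde\beta|\gg\sigma^{-2}Z^{-n-1-\gamma}$, which gives the separation in (i).

In particular, the zeros $\beta$ are distinct. By Proposition 4, only $O(Z^{1/4})$ of them lie in $E(Z^{12/\gamma})$. Discard these. At least $Z^{1-13\gamma}$ triples remain, and they satisfy (N3). ∎

**Lemma 8.** *A node exists.*

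*Proof.* Let $Z$ be large, and let $x_0$ lie in the middle third of $I$. Choose $T=(t_0,\dots,t_n)\equiv P_*\pmod M$ as follows. First take $t_2,\dots,t_n\in[Z,Z+M]$. Then choose $t_1$ so that $|T'(x_0)-Z^{1-\gamma}|\le M$. Finally choose $t_0$ so that $|T(x_0)|\le M$.

We have $\|T\|\asymp Z$. Lemma 6 gives a zero $\beta=x_0+O(Z^{\gamma-1})$ with $\sigma(T,\beta)\asymp Z^\gamma$.

Letting $x_0$ run over points spaced $Z^{-1/2}$ apart, we obtain $\gg Z^{1/2}$ distinct zeros. One of them lies outside $E(Z^{12/\gamma})$. Together with the primitive vector obtained from $T$ and the parameter $H=Z^2$, it forms a node. ∎

## 5. Proofs of Theorems 1 and 2

Start from one node and apply Proposition 7 repeatedly. The nested intervals define a Cantor set $\mathcal K\subset I$. Each nonzero integer form has finitely many zeros in $I$. So $\mathbf f(\xi)$ is totally irrational for all but countably many $\xi\in\mathcal K$.

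Fix such a $\xi$. Let $(P_i,\alpha_i,H_i)_{i\ge0}$ be its branch of the tree, and let $Q^{(i)}$ be the form in (14) at step $i$. List the forms
$$P_0,\ Q^{(0)},\ P_1,\ Q^{(1)},\ \dots$$
as $F_0,F_1,\dots$. By (14),
$$|F_i(\xi)|\le\|F_{i+1}\|^{-\omega}\qquad\text{for all }i.$$
The norms are unbounded. Otherwise some $P$ would occur infinitely often among the $P_i$, and $\alpha_i\to\xi$ would give $P(\xi)=0$.

Given $t\ge\|F_0\|$, take the least $i$ with $\|F_{i+1}\|>t$. Then $\|F_i\|\le t$ and $|F_i(\xi)|<t^{-\omega}$. Hence
$$\widehat w(\mathbf f(\xi))\ge n+\gamma^3.$$
Taking $\gamma=1/(24n)$ proves Theorem 2(a).

For the dimension bounds, let $\mu$ be the probability measure on $\mathcal K$ that divides the mass of each node equally among its children. It has no atoms. For $\xi\in\mathcal K$, let $Z_0<Z_1<\cdots$ be the values of $Z$ along its branch. Put
$$r_i=Z_i^{-n-1-2\gamma},\qquad\kappa=\frac{1-13\gamma}{n+1+2\gamma}.$$
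If $r<r_i$, then by Proposition 7(i) the interval $[\xi-r,\xi+r]$ meets only one interval of generation $i+1$. Therefore
$$\mu([\xi-r,\xi+r])\le Z_i^{-(1-13\gamma)}=r_i^\kappa\qquad(r<r_i).\tag{16}$$

Taking $r=r_i/2$ shows that the upper local dimension of $\mu$ is at least $\kappa$ at every point of $\mathcal K$. By the mass distribution principle for packing dimension [5, Proposition 2.3], $\mathcal K$ has packing dimension at least $\kappa$. Removing countably many points does not affect this. Letting $\gamma\to0$ proves (b).

Under the hypothesis of (c), we have $Z_{i+1}\le H_{i+1}^{A_1}=Z_i^{2A_1}$. For $r_{i+1}\le r<r_i$, inequality (16) then gives
$$\mu([\xi-r,\xi+r])\le r^{\kappa/(2A_1)}.$$
So $\mathcal K$ has Hausdorff dimension at least $\kappa/(2A_1)>0$. Taking $\gamma=1/(24n)$ proves (c).

Theorem 1 is the case $\mathbf f(x)=(x,\dots,x^n)$ of (c), after removing the countably many algebraic numbers. ∎

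## 6. Proof of Theorem 3

The word $u$ is Sturmian, so $\xi=\xi_s$ is transcendental by [1]. We recall its quadratic approximations, following [3].

Let $q_k$ be the denominator of $[0;m_k]$. Denominators are multiplicative under concatenation of two words, up to a factor $2$. Hence $q_{k+1}\asymp q_k^sq_{k-1}$, and $\log q_{k+1}/\log q_k\to\rho$. The number $\alpha_k=[0;m_k,m_k,\dots]$ is a root of an integer quadratic polynomial $P_k$ of height $\ll q_k$.

By induction, the words $m_{k+1}m_k$ and $m_km_{k+1}$ differ only in their last two letters. For $k\ge2$, the first is a prefix of $u$ and the second is a prefix of $m_km_k\cdots$. Thus $|\xi-\alpha_k|\ll(q_kq_{k+1})^{-2}$, and
$$|P_k(\xi)|\le q_k^{-w+o(1)},\qquad w=2\rho+1.$$

Let $n=2j\le2s-4$, so that $w>n+4$. Given a large $t$, choose $k$ with $q_k\le t<q_{k+1}$. Write $t=q_k^x$, so that $1\le x\le\rho+o(1)$, and put $i=\min(\lfloor x\rfloor,j)$.

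Dirichlet's theorem gives a nonzero integer polynomial $G$ of degree at most $n-2i$ and height $\ll q_k^{x-i}$ with
$$|G(\xi)|\ll q_k^{-(n-2i)(x-i)}.$$
When $i=j$ we take $G=1$. The product $P_k^iG$ has degree at most $n$ and height $\ll t$. Its absolute value at $\xi$ is at most $t^{-e+o(1)}$, where
$$e=\frac{iw+(n-2i)(x-i)}x.$$

If $i=j$, then
$$e\ge\frac{jw}\rho-o(1)=n+\frac n{2\rho}-o(1).$$
If $i<j$, then $x<i+1$. Since $e$ decreases in $x$,
$$e\ge n+\frac{i(w-n-2)}{i+1}\ge n+1>n+\frac n{2\rho}.$$
This proves the first assertion. For $s=n/2+2$ we have $2\rho<2s+2/s<n+5$, which gives the second. ∎

## 7. Remarks

**The hypothesis on the curve.** In dimension at least two, it suffices that the manifold lie in no *rational* hyperplane [10]. For curves this weaker hypothesis is not enough.

Consider the line $(x,\sqrt2,\sqrt2x)$. Integer forms restrict to it as $a+bx$ with $a,b\in\mathbb Z[\sqrt2]$, so it lies in no rational hyperplane. Suppose that for every large integer $t$ there is a nonzero form of height at most $t$ with $|a_t+b_tx|=o(t^{-3})$. A nonzero element of $\mathbb Z[\sqrt2]$ with coefficients at most $t$ has size $\gg1/t$, so $b_t\ne0$.

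The number $a_tb_{t+1}-a_{t+1}b_t$ is $o(t^{-2})$, and its conjugate is $O(t^2)$. It therefore vanishes for large $t$, and $a_t/b_t$ is eventually constant. Since $|b_t|\gg1/t$, this forces $x\in\mathbb Q(\sqrt2)$. So the line contains no totally irrational very singular point.

**Wirsing's conjecture.** This conjecture, recalled in a stronger form in [2, §2.3], asserts that the exponent $w_n^*(\xi)$ of approximation by algebraic numbers of degree at most $n$ is at least $n$ for every transcendental $\xi$. The method of Davenport and Schmidt [4] gives $w_n^*\ge1/\widehat\lambda_n$. The conjecture would thus have followed from the identity $\widehat\lambda_n=1/n$. Theorem 1 shows that this identity fails in every degree $n\ge2$. It does not decide the conjecture itself.

**The exponent.** We have not optimised the constant $(24n)^{-3}$. The supremum of $\widehat w_n$ remains unknown for $n\ge3$.
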